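\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathfrak X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\A}{\mathbf A}
\newcommand{\kk}{\mathbf k}
\newcommand{\p}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Zf}{Z_T^{\rm free}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[Classical field limit for almost-bosonic anyons]{Classical field limit for almost-bosonic anyons: the Chern--Simons--Schr\"odinger Gibbs measure}
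\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the grand-canonical Gibbs state of two-dimensional anyons with statistics parameter $\alpha=\beta/T$ as the temperature $T$ tends to infinity. We construct the Gibbs measure of the Chern--Simons--Schr\"odinger (average-field) energy for every $\beta>0$ and every nonnegative quartic coupling. We then prove that it describes the limit of the partition function, of all reduced density matrices and of the density fluctuations. The result holds for \emph{ideal} anyons, which are point-like and interact only through their statistics. For them the limiting theory contains a Wick-ordered quartic term with coupling $2\pi\beta$. For extended anyons of polynomially or subexponentially small radius this term is absent. The only parameters to be tuned are the chemical potential and a uniform magnetic field.
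\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Anyons are identical particles in the plane whose wavefunction picks up a phase $e^{i\pi\alpha}$ under exchange. In the magnetic gauge picture they are bosons, each carrying a magnetic flux $2\pi\alpha$. We confine them to a bounded connected open set $\Omega\subset\R^2$ with smooth boundary, and consider
\begin{equation}\label{eq:H}
H_N^R=\sum_{j=1}^N(\p_j+\A_j^R)^2,\qquad
\A_j^R=\alpha\sum_{l\ne j}\kk_R(x_j-x_l)+\A_{\rm ext}(x_j),\qquad \p_j=-i\nabla_j,
\end{equation}
on the symmetric subspace of $L^2(\Omega^N)$, with Dirichlet boundary conditions.

\subsection{Ideal and extended anyons}
The parameter $R\ge0$ is the radius of the flux. We set
\[
w_0=\log|\cdot|,\qquad \chi_R=\frac{\one_{B(0,R)}}{\pi R^2},\qquad w_R=w_0*\chi_R,\qquad \kk_R=\nabla^\perp w_R .
\]
The particles are called \emph{extended} anyons if $R>0$ and \emph{ideal} anyons if $R=0$. As usual, $H_N^0$ is the Friedrichs extension from smooth symmetric functions with compact support in $\Omega^N$ that vanish near the diagonals $\{x_j=x_l\}$.

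We fix $\beta,m>0$ and let the temperature $T$ tend to infinity, with
\begin{equation}\label{eq:scaling}
\tau=\frac1T,\qquad \alpha=\beta\tau,\qquad c_\tau=-\frac{\log(1-e^{-m\tau})}{4\pi},\qquad \A_{\rm ext}=-\beta c_\tau\,\kk_0*\one_\Omega .
\end{equation}
The density of the gas will be $c_\tau T\sim T\log T/(4\pi)$ to leading order. The potential $\A_{\rm ext}$ generates the uniform field $-2\pi\beta c_\tau$ in $\Omega$, which cancels the mean statistical field.

\subsection{Average-field approximation}
At zero temperature and with $\alpha N\to\beta$, the gas is expected to condense into a minimiser of the average-field, or Chern--Simons--Schr\"odinger (CSS), energy \cite{JP}
\begin{equation}\label{eq:CSS}
\mathcal E[u]=\int\big|(\p+\beta\,\kk_0*|u|^2)u\big|^2+m|u|^2+\lambda|u|^4 .
\end{equation}
For trapped extended anyons this was proved, with $\lambda=0$, by Lundholm and Rougerie \cite{LR} and Girardot \cite{Gir} when $R$ is a small negative power of $N$. Visconti \cite{Vis} reached all $R=N^{-\eta}$ and $R=e^{-N^\kappa}$ with $\kappa<1$. For smaller radii, Ataei, Lundholm and Girardot \cite{ALG} proved an upper bound in which $\lambda>0$, with $\lambda=2\pi\beta$ for ideal anyons. The time-dependent equation was derived by Girardot and Lee \cite{GL} and, for exponentially small radii, by Lee and Triay \cite{LT}.

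\subsection{The field theory point of view}\label{sec:measure}
All these results describe a single condensate wavefunction. If \eqref{eq:CSS} is the classical field theory of anyons, it should also describe their thermal equilibrium, through the formal measure $e^{-\mathcal E[u]}\dd u$. For bosons with scalar interactions, limits of this kind were established by Lewin, Nam and Rougerie \cite{LNR} and by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS1}. Local field theories were obtained in \cite{FKSS2,NZZ,JR,CKRT,NYZ,Liang}. We know of no such limit involving a gauge field, and of no earlier construction of the two-dimensional CSS measure.

Two new obstacles appear. First, the interaction in \eqref{eq:CSS} contains a derivative. Even a fixed smooth vector potential makes the Gaussian measure singular with respect to the free field, so we cannot start from a density with respect to the latter. Second, Wick ordering of the quartic term requires a chemical potential tending to $+\infty$. For ideal anyons no repulsive potential is there to balance it, and stability has to come from the exchange phases alone.

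We now define regularised measures. Let $h=-\Delta+m$ on $\Omega$ with Dirichlet conditions, and let $G$ be the kernel of $h^{-1}$. For a smooth real vector field $A$, let $h_A=(\p+A)^2+m$ and let $\gamma_A$ be the complex Gaussian measure with covariance $h_A^{-1}$. Put
\[
D(A)=\exp\int_0^\infty\Tr\big(e^{-Lh_A}-e^{-Lh}\big)\frac{\dd L}{L},\qquad
g_A(x)=\int_0^\infty\Big(e^{-Lh_A}(x,x)-\frac{e^{-mL}}{4\pi L}\Big)\dd L ,
\]
and write $g$ for $g_A$ at $A=0$. Functions on $\Omega$ are extended by zero. The number $D(A)$ is the gauge-invariant ratio $\det h/\det h_A$, so $D(A)\gamma_A$ is the rigorous meaning of $e^{-\langle u,h_Au\rangle}\dd u$. Under $\gamma_A$ we define the renormalised density
\[
\sigma=\wick{|u|^2}+g_A,
\]
with Wick ordering relative to $\gamma_A$. Formally, $\sigma$ is $|u|^2$ minus an infinite constant that depends neither on $x$ nor on $A$. It belongs to the Hilbert space $\X$ of real distributions in $H^{-3}(\R^2)$ supported in $\overline\Omega$.

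Fix a radial $0\le\zeta\in C_c^\infty(B(0,1))$ of integral one. For $\eps\le1/2$ let $\zeta_\eps=\eps^{-2}\zeta(\cdot/\eps)$, $v_\eps=\zeta_\eps*\zeta_\eps$ and $\kk^\eps=\kk_0*\zeta_\eps$. Following \cite{FKSS2}, we regularise the Wick-ordered quartic term by a function of the density:
\begin{equation}\label{eq:Ueps}
U_\eps(\sigma)=\int\Big(\tilde\sigma_\eps^2+(4g-2G_\eps)\tilde\sigma_\eps+2g^2\Big)-\iint v_\eps(x-y)G(x,y)^2 .
\end{equation}
Here $\tilde\sigma_\eps=\zeta_\eps*(\sigma-g)$ and $G_\eps(z)=\iint\zeta_\eps(z-x)\zeta_\eps(z-y)G(x,y)$.

It remains to impose the Gauss law $\operatorname{curl}A=2\pi\beta\sigma$. Let $\Pi_n$ be the projection onto the first $n$ vectors of an orthonormal basis of $\X$. Let $\delta_n$ be a probability density on $\Pi_n\X$ supported in the ball of radius $1/n$. We define a positive measure on pairs $(u,\sigma)$ by
\begin{equation}\label{eq:nu}
\nu_{\eps,n}(\Phi)=\int_{\Pi_n\X}\dd\xi\,D(A_\xi)\int\Phi(u,\sigma)\,\delta_n(\xi-\Pi_n\sigma)\,e^{-\lambda U_\eps(\sigma)}\,\gamma_{A_\xi}(\dd u),\qquad A_\xi=\beta\,\kk^\eps*\xi .
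\end{equation}

\subsection{Main result}
We first construct the limiting measure.

\begin{theorem}[The CSS Gibbs measure]\label{th:measure}
Let $\beta,m>0$ and $\lambda\ge0$. The limit $z_{\beta,\lambda}=\lim_{\eps\to0}\lim_{n\to\infty}\nu_{\eps,n}(1)$ exists and lies in $(0,\infty)$. In the same iterated limit, the finite-dimensional distributions of $\nu_{\eps,n}/\nu_{\eps,n}(1)$ converge to those of a probability measure $\nu_{\beta,\lambda}$ on pairs of distributions $(u,\sigma)$, and all moments of $u$ converge. The limits do not depend on $\Pi_n$ and $\delta_n$.
\end{theorem}

On the bosonic Fock space, with creation and annihilation operators $a^*$ and $a$, define
\begin{equation}\label{eq:GC}
\HH=\bigoplus_{N\ge0}\Big(H_N^R+(m-4\lambda c_\tau)N+2\lambda c_\tau^2|\Omega|T\Big),\qquad Z_T=\Tr e^{-\HH/T},\qquad \Gamma_T=\frac{e^{-\HH/T}}{Z_T}.
\end{equation}
Here $\lambda$ enters only through the chemical potential and an additive constant. Let $\Zf=\Tr e^{-\dd\Gamma(h)/T}$ be the partition function of the ideal Bose gas.

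\begin{theorem}[Classical field limit]\label{th:main}
Let $\beta,m>0$, assume \eqref{eq:scaling}, and consider one of the following cases.
\begin{itemize}
\item[(I)] Ideal anyons: $R=0$ and $\lambda=2\pi\beta$.
\item[(E)] Extended anyons: $R=T^{-\eta}$ with $\eta>0$, or $R=e^{-T^\kappa}$ with $0<\kappa<1$, and $\lambda=0$.
\end{itemize}
Then
\begin{equation}\label{eq:mainZ}
\boxed{\lim_{T\to\infty}\frac{Z_T}{\Zf}=z_{\beta,\lambda}.}
\end{equation}
For all $k\ge1$ and $f\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:mainDM}
\lim_{T\to\infty}T^{-k}\Tr\big[\Gamma_T\,a^*(f)^ka(f)^k\big]=\int|\langle f,u\rangle|^{2k}\,\dd\nu_{\beta,\lambda}.
\end{equation}
Finally, let the positions $x_j$ be distributed according to $\Gamma_T$. For every real $\psi\in C_c^\infty(\R^2)$, the law of $T^{-1}\sum_j\psi(x_j)-c_\tau\int_\Omega\psi$ converges to the law of $\langle\psi,\sigma\rangle$ under $\nu_{\beta,\lambda}$.
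\end{theorem}

\begin{remark}
By polarisation, \eqref{eq:mainDM} gives the convergence of each rescaled reduced density matrix, tested against products of test functions, to $\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\,\dd\nu_{\beta,\lambda}$. In case (I) the chemical potential is $2\beta\log T-2\beta\log m-m+o(1)$, and its finite part takes every real value as $m$ varies. We do not treat the crossover $R=e^{-\omega T}$, where \cite{ALG} suggests $\lambda=2\pi\beta\tanh(\beta\omega)$. Nor do we prove convergence of the density matrices in a Schatten norm.
\end{remark}

\noindent\textbf{Organisation of the paper.} Section~\ref{sec:prelim} sets up the path representations and explains the strategy. Section~\ref{sec:proof} deduces Theorems~\ref{th:measure} and~\ref{th:main} from four estimates, Lemmas~\ref{lem:phase}--\ref{lem:large}. These are proved in Section~\ref{sec:estimates}.

\section{Notation, preliminaries and proof strategy}\label{sec:prelim}

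\subsection{Notation}
The positive constants $C$ and $c$ may change from line to line. They do not depend on $T$, $N$ or $\eps$, and $T$ is always large. We write $\langle p\rangle=(1+|p|^2)^{1/2}$. Let $e_1$ be the lowest eigenvalue of $h$ and $\varphi>0$ its normalised eigenfunction.

Let $\dd_\tau L$ be the measure $\tau\sum_{n\ge1}\delta_{n\tau}$ if $\tau>0$, and Lebesgue measure on $(0,\infty)$ if $\tau=0$. Define $G_\tau=\int e^{-Lh}\dd_\tau L$, and define $g_\tau$ like $g$ with $\dd_\tau L$ in place of $\dd L$. For $\tau>0$ and $x\in\Omega$ we have $G_\tau(x,x)=c_\tau+g_\tau(x)$ and $G_\tau\le c_\tau\le C\log T$. The Dirichlet heat kernel is bounded by the free one, and on the diagonal they differ by at most $CL^{-1}e^{-c\dist(x,\partial\Omega)^2/L}$. Hence
\begin{equation}\label{eq:G}
0\le G_\tau(x,y)\le C\big(1+\log_+|x-y|^{-1}\big),\qquad |g_\tau(x)|\le C\big(1+\log_+\dist(x,\partial\Omega)^{-1}\big).
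\end{equation}
By dominated convergence, $G_\tau\to G$ and $g_\tau\to g$ in every $L^q$ with $q<\infty$.

Let $U_{\eps,\tau}$ be given by \eqref{eq:Ueps} with $G_\tau,g_\tau$ in place of $G,g$. It converges to $U_\eps=U_{\eps,0}$ uniformly on bounded subsets of $\X$. Completing the square and using \eqref{eq:G}, we find
\begin{equation}\label{eq:lower}
U_{\eps,\tau}\ge-C_0\log^2\eps .
\end{equation}

For ideal anyons we use an auxiliary Hamiltonian of Pauli type,
\begin{equation}\label{eq:Pauli}
\tilde H_N=H_N^b+2\pi\alpha\sum_{j\ne l}\chi_b(x_j-x_l),\qquad b=e^{-\log^2T}.
\end{equation}
We define $\tilde\HH$ by \eqref{eq:GC}, with $\tilde H_N$ in place of $H_N^R$ and $\lambda=2\pi\beta$.

\subsection{Loops and open paths}
Let $W^L_{x,y}$ be the Wiener measure, for the generator $\Delta$, on paths $\omega:[0,L]\to\Omega$ from $x$ to $y$, normalised to have mass $e^{-Lh}(x,y)$. For $\tau\ge0$ set
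\[
\mu_\tau^{\rm loop}=\int\frac{\dd_\tau L}{L}\int\dd x\,W^L_{x,x},\qquad
\mu_\tau^{\rm open}=\int\dd_\tau L\iint\dd x\,\dd y\,\varphi(x)\varphi(y)W^L_{x,y}.
\]
The total mass $|\mu_\tau^{\rm open}|$ is at most $1/e_1$. Let $\PP_\tau$, with expectation $\E_\tau$, be the law of the Poisson process of intensity $\mu_\tau=\mu_\tau^{\rm loop}+\mu_\tau^{\rm open}$. We use the Mecke formula and the second moment formulas for Poisson sums \cite{LP}.

The measure $\mu_\tau$ is invariant under reversal of paths. Forgetting that paths stay in $\Omega$, we have
\begin{equation}\label{eq:dom}
\mu_\tau\le C\int\dd_\tau L\,e^{-mL}\int_\Omega\dd x\,\big(L^{-2}P^{L,\rm br}_x+P^{L,\rm BM}_x\big).
\end{equation}
Here $P_x^{L,\rm br}$ is the law of a Brownian bridge from $x$ to $x$, and $P_x^{L,\rm BM}$ is that of a Brownian motion started at $x$. Under either law, an adapted process $Y$ satisfies
\begin{equation}\label{eq:Ito}
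\Big\|\int_0^LY_t\cdot\dd\omega_t\Big\|_{L^q}\le C\sqrt L\,\sup_t\|Y_t\|_{L^{2q}},\qquad q=1,2 .
\end{equation}
This follows from It\^o's isometry and H\"older's inequality, since the drift of the bridge has $L^4$ norm at most $C(L-t)^{-1/2}$. By time reversal, \eqref{eq:Ito} also holds for backward integrals of functionals of the future increments.

A path has an occupation measure $\ell_\omega=\int_0^L\delta_{\omega_t}\dd t$ and a current $J_\omega$, defined by the Stratonovich integral $\langle A,J_\omega\rangle=\int A(\omega_t)\circ\dd\omega_t$. Reversal preserves $\ell_\omega$ and changes the sign of $J_\omega$. For divergence-free $A$, the forward, backward and Stratonovich integrals agree. For a loop we may subtract the constant $A(\omega_0)$, so \eqref{eq:Ito} gives $\|\langle A,J_\omega\rangle\|_{L^2}\le CL\|\nabla A\|_\infty$. Therefore
\[
\bar\sigma=g_\tau+\Big(\sum_{\rm loops}\ell_\omega-\E_\tau\sum_{\rm loops}\ell_\omega\Big)+\sum_{\rm open}\ell_\omega,\qquad J=\sum_\omega J_\omega
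\]
have Fourier transforms with second moments at most $C\langle p\rangle^2$, uniformly in $\tau$. For $\tau=0$ the sums are $L^2$ limits of sums over loops longer than a cutoff. Thus $(\bar\sigma,J)$ is bounded in $H^{-5/2}$ in mean square, and its laws are tight in $\X^3$. For $\tau>0$ we simply have $\bar\sigma=\sum_\omega\ell_\omega-c_\tau\one_\Omega$.

For $k\ge0$ and $f/\varphi$ bounded, define the bounded random variable
\[
I_{k,f}=(k!)^2e^{|\mu_\tau^{\rm open}|}\,\one(\text{there are exactly $k$ open paths})\prod_{\rm open}\frac{\overline{f(\omega_0)}f(\omega_L)}{\varphi(\omega_0)\varphi(\omega_L)} .
\]
Part (b) of the next lemma is a form of Symanzik's representation \cite{Sym,LeJan}.

\begin{lemma}\label{lem:soup}
\textup{(a)} As $\tau\to0$, $(\bar\sigma,J)$ converges in law. Moreover $\E_\tau[I_{k,f}\Phi(\bar\sigma,J)]\to\E_0[I_{k,f}\Phi(\bar\sigma,J)]$ for every bounded continuous $\Phi$.

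\textup{(b)} For smooth $A$ and bounded measurable $\Phi$,
\[
D(A)\int\Phi(\sigma)|\langle f,u\rangle|^{2k}\,\dd\gamma_A=\E_0\big[I_{k,f}\Phi(\bar\sigma)e^{i\langle A,J\rangle}\big].
\]
\end{lemma}

\begin{proof}
By the Feynman--Kac--It\^o formula \cite{SimFI} and the exponential formula for Poisson processes, $\E_\tau[I_{k,f}e^{i\langle\psi,\bar\sigma\rangle+i\langle A,J\rangle}]$ equals
\begin{equation}\label{eq:Fourier}
k!\Big(\int\langle f,e^{-L(h_A-i\psi)}f\rangle\dd_\tau L\Big)^k
\exp\Big(i\langle\psi,g_\tau\rangle+\int\Tr\big[e^{-L(h_A-i\psi)}-e^{-Lh}-iL\psi e^{-Lh}\big]\frac{\dd_\tau L}{L}\Big).
\end{equation}
By reversal, the trace equals $\int\dd x\int(e^{iY}-1-iY)\,\dd W^L_{x,x}$ with $Y=\langle\psi,\ell_\omega\rangle+\langle A,J_\omega\rangle$. It is continuous in $L$ and bounded by $CLe^{-mL}$. The same estimate shows that $D(A)$ and $g_A$ are well defined. Hence the Riemann sums in \eqref{eq:Fourier} converge. With tightness this proves the second claim in (a). The first follows by taking $f=\varphi$ and summing over $k$ with weights $(k!)^{-2}$.

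For (b) it suffices to take $\Phi=e^{i\langle\psi,\cdot\rangle}$. The Gaussian integral then equals
\[
k!\,\langle f,(h_A-i\psi)^{-1}f\rangle^k\,e^{i\langle\psi,g_A\rangle}\,{\det}_2\big(1-ih_A^{-1/2}\psi h_A^{-1/2}\big)^{-1}.
\]
The last factor is $\exp\int\Tr[e^{-L(h_A-i\psi)}-e^{-Lh_A}-iL\psi e^{-Lh_A}]\,\dd L/L$. Multiplying by $D(A)$ gives \eqref{eq:Fourier} with $\tau=0$.
\end{proof}

\subsection{Path representation of the quantum gas}
For $\tau>0$, cut all paths at the multiples of $\tau$. This produces $N$ pieces $\omega_j:[0,\tau]\to\Omega$. Put $X(t)=(\omega_j(t))_j$, $\rho(t)=\tau\sum_j\delta_{\omega_j(t)}$ and $\sigma(t)=\rho(t)-c_\tau\one_\Omega$. The time average of $\sigma(t)$ is $\bar\sigma$. Define
\begin{gather*}
S_R=\sum_j\int_0^\tau\A_j^R(X(t))\circ\dd\omega_j(t),\\
\cU=\frac1\tau\int_0^\tau\Big(\tau^2\sum_{j\ne l}\chi_b(\omega_j(t)-\omega_l(t))-4c_\tau\tau N+2c_\tau^2|\Omega|\Big)\dd t .
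\end{gather*}
Let $\HH'$ be either $\HH$ in case (E), or $\tilde\HH$, in which case $R=b$ and $\lambda=2\pi\beta$. For any set $\mathcal I$ of particle numbers, Ginibre's representation \cite{Gin} reads
\begin{equation}\label{eq:Ginibre}
\frac{\tau^k}{\Zf}\Tr\big[\one(N\in\mathcal I)\,e^{-\tau\HH'}a^*(f)^ka(f)^k\big]=\E_\tau\big[I_{k,f}\,\one(N\in\mathcal I)\,e^{iS_R-\lambda\cU}\big].
\end{equation}
For $k=0$, a bounded function of the positions may be inserted on the left, and the same function of $X(0)$ on the right. To obtain \eqref{eq:Ginibre}, one applies the Feynman--Kac--It\^o formula for each $N$ and decomposes the symmetrising permutation into cycles and $k$ chains. A cycle of length $n$ has weight $1/n=\tau/L$, and the chains can be matched to their endpoints in $k!$ ways. The formula holds for any bounded continuous divergence-free vector potentials that respect the permutation symmetry.

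The next lemma describes the pieces on half a period. Let $s=\tau/2$ and $W=\iint W^s_{x,y}\,\dd x\,\dd y$. Let $u_\tau$ be the complex Gaussian field with covariance $\tau\sum_{n\ge1}e^{-(n\tau-s)h}$, with expectation denoted by $\mathbf E$. Set
\[
v=u_\tau+a_\tau\varphi,\qquad a_\tau=\frac{\tau e^{-se_1/2}}{1-e^{-\tau e_1}},\qquad
\varpi_v(\dd\omega)=\tau^{-1}v(\omega_0)\overline{v(\omega_s)}\,W(\dd\omega).
\]

\begin{lemma}\label{lem:Gauss}
For a bounded function $\Phi$ of $r$ paths on $[0,s]$,
\begin{equation}\label{eq:factorial}
\E_\tau\sum_{j_1,\dots,j_r\ \rm distinct}\Phi(\omega_{j_1},\dots,\omega_{j_r})=\mathbf E\int\Phi\,\dd\varpi_v^{\otimes r}.
\end{equation}
The $r$-point correlation function of $X(0)$ is at most $C_r(T\log T)^r$, and $(\mathbf E\|v\|_\infty^q)^{1/q}\le C\sqrt q\log T$ for $q\ge2$.
\end{lemma}

\begin{proof}
On the left of \eqref{eq:factorial}, group the $r$ pieces according to the path that contains them, and use the Mecke formula. The pieces on a loop form a cycle and those on an open path form a chain. Consecutive pieces are linked by the kernel of $\sum_{n\ge1}e^{-(n\tau-s)h}$. Summing over the lengths of the two ends of an open path gives $\tau^{-1}a_\tau^2$ times the values of $\varphi$ at the two ends of the chain. This is the expansion of the right side by Wick's theorem.

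The bound on correlations follows from \eqref{eq:factorial} and H\"older's inequality, since $\mathbf E|v(x)|^2\le C\log T$. Finally, write $u_\tau=e^{-\tau h/8}u'$. The Gaussian field $u'$ also has pointwise variance at most $C\log T$. For $r=\log T$ we have $\|u_\tau\|_\infty\le C\tau^{-1/r}\|u'\|_{r}\le C\|u'\|_r$. The $q$-th moment norm of $\|u'\|_r$ is at most $C(\max(q,r)\log T)^{1/2}$.
\end{proof}

\subsection{Strategy of proof}
In \eqref{eq:Ginibre} and Lemma~\ref{lem:soup} the gauge field appears as a phase. Its modulus is one, so second moment estimates suffice to remove its regularisation. The usefulness of this for gauge theories goes back to \cite{BFS}; see also \cite{Sau} for a renormalised loop representation of the abelian Higgs model. The price is that a limit of oscillatory integrals could vanish. We exclude this by combining the positivity of \eqref{eq:nu} with a large-mass limit.

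For ideal anyons we must also extract the repulsion hidden in the phases. We show that $H_N^0$ and $\tilde H_N$ are close in the norm resolvent sense, with an error polynomial in $N$ times a power of $b$. This makes their Gibbs states close in trace norm. The link between ideal anyons and a Pauli term, through the factor $\prod|x_j-x_l|^\alpha$, is known from perturbation theory \cite{Ouv} and appears in \cite{ALG} as the case $g=2$. The potential in $\tilde H_N$ is then controlled by Nelson's argument \cite{Nel,SimP}. Its range $b$ is far below the interparticle distance, and we obtain the required high moments from Lemma~\ref{lem:Gauss}.

\section{Classical field limit: proof of Theorems \ref{th:measure} and \ref{th:main}}\label{sec:proof}

Define
\[
S^\eps=\beta\langle\kk^\eps*\bar\sigma,J\rangle,\qquad \cU_\eps=\frac1\tau\int_0^\tau U_{\eps,\tau}(\sigma(t))\,\dd t,\qquad \eps_T=T^{-1/8}.
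\]
Note that $S^\eps$ is a continuous function of $(\bar\sigma,J)$. We use the following two lemmas.

\begin{lemma}[Phase estimates]\label{lem:phase}
Let $\tau>0$.
\begin{itemize}
\item[(a)] If $R=b$, or $R$ is as in case \textup{(E)}, then $\E_\tau|e^{iS_R}-e^{iS^{\eps_T}}|\to0$. Moreover,
\begin{equation}\label{eq:static}
\sup_t\E_\tau\big|\langle e^{-ip\cdot x},\sigma(t)-\bar\sigma\rangle\big|^2\le C\tau^2\langle p\rangle^4\log T .
\end{equation}
\item[(b)] For $\eps'<\eps\le1/2$ we have $\E_\tau|S^\eps-S^{\eps'}|^2\le C\eps^{1/2}$.
\item[(c)] Let $M\ge2m$. Under the Poisson process of intensity $e^{-(M-m)L}\mu_\tau^{\rm loop}$, with $\bar\sigma=\sum\ell_\omega-c_\tau\one_\Omega$ as before, the second moment of $S^\eps$ is at most $CM^{-1/4}\log^2(M/m)$.
\end{itemize}
\end{lemma}

\begin{lemma}[Quartic estimates]\label{lem:quartic}
There is $\theta\in(0,1/4)$ such that $\|\cU-\cU_\eps\|_{L^q(\PP_\tau)}\le Cq^6\eps^\theta$ for all even $q$ and all $\eps_T\le\eps\le1/2$.
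\end{lemma}

\noindent\textbf{Removal of the cutoff.}
Chebyshev's inequality with $q\approx c\eps^{-\theta/6}$, together with \eqref{eq:lower}, gives
\begin{equation}\label{eq:tail}
\PP_\tau\big(\cU<-C_0\log^2\eps-1\big)\le C\exp(-c\eps^{-\theta/6}),\qquad \eps_T\le\eps\le\tfrac12 .
\end{equation}
Let $\delta=\theta/100$. On the event $N\le T^{1+\delta}$ we have $\cU\ge-CT^\delta\log T$. The bound \eqref{eq:tail} is doubly exponential in $|\log\eps|$, and at $\eps=\eps_T$ it equals $C\exp(-cT^{\theta/48})$. Integrating the tail, we obtain
\begin{equation}\label{eq:Nelson}
\sup_T\E_\tau\big[\one(N\le T^{1+\delta})e^{-q\cU}\big]<\infty\qquad\text{for all }q>0 .
\end{equation}

For fixed $\eps$, \eqref{eq:static} shows that $\cU_\eps-U_{\eps,\tau}(\bar\sigma)\to0$ in probability. By Lemma~\ref{lem:soup}(a) and Fatou's lemma, the estimates therefore pass to $\tau=0$. For $\eps'<\eps$ we get
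\[
\E_0|S^\eps-S^{\eps'}|^2\le C\eps^{1/2},\qquad \|U_\eps(\bar\sigma)-U_{\eps'}(\bar\sigma)\|_{L^q(\PP_0)}\le Cq^6\eps^\theta .
\]
Thus $S=\lim S^\eps$ and $U=\lim U_\eps(\bar\sigma)$ exist in $L^2(\PP_0)$, and $U$ is a function of $\bar\sigma$. The argument for \eqref{eq:Nelson}, now with the lower bound \eqref{eq:lower} for $U_{\eps'}$, gives $\sup_{\eps'}\E_0e^{-qU_{\eps'}}<\infty$ for all $q>0$.

\medskip
\noindent\textbf{Proof of Theorem \ref{th:measure}.}
By Lemma~\ref{lem:soup}(b), for bounded measurable $\Phi$,
\[
\nu_{\eps,n}\big(\Phi(\sigma)|\langle f,u\rangle|^{2k}\big)=\E_0\Big[I_{k,f}\Phi(\bar\sigma)e^{-\lambda U_\eps(\bar\sigma)}\int\delta_n(\xi-\Pi_n\bar\sigma)e^{i\langle A_\xi,J\rangle}\dd\xi\Big].
\]
The inner integral has modulus at most one and tends to $e^{iS^\eps}$ as $n\to\infty$. By uniform integrability,
\begin{equation}\label{eq:limit}
\lim_{\eps\to0}\lim_{n\to\infty}\nu_{\eps,n}\big(\Phi(\sigma)|\langle f,u\rangle|^{2k}\big)=\E_0\big[I_{k,f}\Phi(\bar\sigma)e^{iS-\lambda U}\big].
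\end{equation}

We show that $z_{\beta,\lambda}>0$. Let $\E^{\rm loop}$ be $\E_0$ conditioned on the absence of open paths, and put $F=\E^{\rm loop}[e^{iS}\mid\bar\sigma]$. Then $z_{\beta,\lambda}=\E^{\rm loop}[Fe^{-\lambda U}]$. Since $\nu_{\eps,n}$ is positive, \eqref{eq:limit} with $k=0$, $\lambda=0$ and arbitrary $\Phi\ge0$ shows that $F\ge0$. It is therefore enough to show that $F$ is not almost surely zero.

Weighting by a normalised multiple of $e^{-(M-m)\langle1,\bar\sigma\rangle}$ turns the intensity into $e^{-(M-m)L}\mu_0^{\rm loop}$. Lemma~\ref{lem:phase}(c) passes to $\tau=0$ as above, because the proof of Lemma~\ref{lem:soup}(a) applies with mass $M$. Hence the weighted mean of $e^{iS}$ tends to $1$ as $M\to\infty$. The weight is a function of $\bar\sigma$, so this is also the weighted mean of $F$. Thus $F\not\equiv0$.

The measures $\nu_{\eps,n}$ are invariant under $u\mapsto e^{i\phi}u$. Averaging over $\phi$ gives
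\[
\nu_{\eps,n}\big(e^{i\langle\psi,\sigma\rangle+2i\operatorname{Re}\langle f,u\rangle}\big)=\sum_{k\ge0}\frac{(-1)^k}{(k!)^2}\,\nu_{\eps,n}\big(e^{i\langle\psi,\sigma\rangle}|\langle f,u\rangle|^{2k}\big).
\]
The number of open paths is Poisson distributed, so $\sum_k(k!)^{-2}|I_{k,f}|\in L^2(\PP_0)$. We may thus apply \eqref{eq:limit} term by term. The limit is continuous at the origin with respect to $\|\psi\|_{H^3}+\|f/\varphi\|_\infty$. The Bochner--Minlos theorem now provides $\nu_{\beta,\lambda}$. The moments of $u$ converge because those of every order stay bounded. Consequently the right side of \eqref{eq:limit}, with $\Phi=e^{i\langle\psi,\cdot\rangle}$, equals
\begin{equation}\label{eq:identify}
z_{\beta,\lambda}\int e^{i\langle\psi,\sigma\rangle}|\langle f,u\rangle|^{2k}\,\dd\nu_{\beta,\lambda}.
\end{equation}
This proves Theorem~\ref{th:measure}.\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th:main}: positive radius.}
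For $R=b$ and $\lambda=2\pi\beta$ we claim that
\begin{equation}\label{eq:conv}
\E_\tau\big[I_{k,f}e^{i\langle\psi,\sigma(0)\rangle}\one(N\le T^{1+\delta})e^{iS_R-\lambda\cU}\big]\longrightarrow\E_0\big[I_{k,f}e^{i\langle\psi,\bar\sigma\rangle}e^{iS-\lambda U}\big].
\end{equation}
By \eqref{eq:Nelson}, we may replace $e^{-\lambda\cU}$ by $\min(e^{-\lambda\cU},\Lambda)$ at a cost $O(1/\Lambda)$. We may then drop the indicator, since $\E_\tau N\le CT\log T$. By Lemmas~\ref{lem:phase} and~\ref{lem:quartic}, replacing $S_R$, $\cU$, $\sigma(0)$ by $S^\eps$, $U_{\eps,\tau}(\bar\sigma)$, $\bar\sigma$ costs at most $C_\Lambda\eps^\theta+o(1)$. Lemma~\ref{lem:soup}(a) applies to the resulting expression. Letting $T\to\infty$, then $\eps\to0$ and then $\Lambda\to\infty$ proves \eqref{eq:conv}.

In case (E) we have $\lambda=0$, and the same argument gives \eqref{eq:conv} without the indicator. By \eqref{eq:Ginibre} and \eqref{eq:identify}, this proves the theorem in case (E).

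\medskip
\noindent\textbf{Proof of Theorem \ref{th:main}: ideal anyons.}
We need two more lemmas. Write $\Tr_N$ for the trace in the $N$-particle sector.

\begin{lemma}[Comparison estimate]\label{lem:compare}
For $N\le T^2$,
\[
\big\|(1+H_N^0)^{-1}-(1+\tilde H_N)^{-1}\big\|\le T^Cb^{c}.
\]
\end{lemma}

\begin{lemma}[Large particle numbers]\label{lem:large}
In case \textup{(I)}, for all $k\ge0$ and $\delta>0$,
\[
\sum_{N>T^2}N^k\Tr_Ne^{-\tau\HH}+\sum_{T^{1+\delta}<N\le T^2}N^k\Tr_Ne^{-\tau\tilde\HH}=o(\Zf).
\]
\end{lemma}

We also use the diamagnetic inequality \cite{HS}. The semigroups of $H_N^0$ and $\tilde H_N$ are dominated pointwise by the Dirichlet heat semigroup of $\Omega^N$, and hence by that of $\R^{2N}$. The $j$-th Dirichlet eigenvalue of $\Omega$ is at least $cj$, so
\begin{equation}\label{eq:trace}
\sum_N\Tr_Ne^{-\tau H_N/2}\le e^{CT}\qquad\text{for }H_N=H_N^0\text{ and }H_N=\tilde H_N .
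\end{equation}

Let $\Gamma$ and $\tilde\Gamma$ be the restrictions of $e^{-\tau\HH}$ and $e^{-\tau\tilde\HH}$ to $N\le T^2$, and write $H=\bigoplus H_N^0$ and $\tilde H=\bigoplus\tilde H_N$. By \eqref{eq:Ginibre}, \eqref{eq:conv} and Lemma~\ref{lem:large}, all conclusions of the theorem hold for $\tilde\Gamma$. It remains to compare $\Gamma$ with $\tilde\Gamma$.

Bounding $\Tr\Gamma$ from below by the vacuum term and using \eqref{eq:trace}, we find $\Tr[e^{\tau H/2}\Gamma]\le e^{CT\log T}\Tr\Gamma$. Splitting the spectrum of $H$ at $T^3$ then gives $\Tr[(1+H)^4\Gamma]\le CT^{12}\Tr\Gamma$. The same holds for $\tilde H$ and $\tilde\Gamma$. For $0\le E\le E'$ we have
\[
\big(e^{-\tau E/2}-e^{-\tau E'/2}\big)^2\le e^{-\tau E}\min(1,E'-E)^2\le4(1+E)^4e^{-\tau E}\Big(\frac1{1+E}-\frac1{1+E'}\Big)^2 .
\]
Let $(\Psi_i,E_i)$ and $(\tilde\Psi_j,\tilde E_j)$ be the eigenpairs of $H_N^0$ and $\tilde H_N$. By Lemma~\ref{lem:compare},
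\[
\sum_j|\langle\Psi_i,\tilde\Psi_j\rangle|^2\Big(\frac1{1+E_i}-\frac1{1+\tilde E_j}\Big)^2\le T^Cb^c
\]
for each $i$, and likewise with the two bases exchanged. Expanding the Hilbert--Schmidt norm in these bases gives $\|\Gamma^{1/2}-\tilde\Gamma^{1/2}\|_2^2\le T^Cb^c\Tr(\Gamma+\tilde\Gamma)$. By the Cauchy--Schwarz inequality,
\[
\Tr|\Gamma-\tilde\Gamma|\le T^Cb^c\Tr(\Gamma+\tilde\Gamma).
\]
The factor $T^Cb^c$ decays faster than any power of $T$, while $\tau^ka^*(f)^ka(f)^k\le T^k\|f\|^{2k}$ for $N\le T^2$. Hence all conclusions hold for $\Gamma$. By Lemma~\ref{lem:large}, the sectors $N>T^2$ do not contribute. This proves Theorem~\ref{th:main}.\qed

\section{Proof of the main estimates}\label{sec:estimates}

\subsection{Phase estimates: proof of Lemma \ref{lem:phase}}

\emph{Parts \textup{(b)} and \textup{(c)}.}
Let $\kk$ be a smooth, compactly supported, odd and divergence-free vector field with
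\begin{equation}\label{eq:kernel}
|\kk(x)|\le|x|^{-5/4},\qquad|\hat\kk(p)|\le|p|^{-3/4}.
\end{equation}
We prove that the second moment of $\langle\kk*\bar\sigma,J\rangle$ is at most $CM^{-1/4}\log^2(2M/m)$. Here $M=m$ in the setting of (b). We write $\mu$ for the intensity in either setting, so that \eqref{eq:dom} holds with $M$ in place of $m$.

This suffices. By Newton's theorem, $|\kk^\eps-\kk^{\eps'}|\le|x|^{-1}\one_{|x|\le\eps}$, and its Fourier transform is bounded by $C\min(|p|^{-1},\eps)$. So $c\eps^{-1/4}(\kk^\eps-\kk^{\eps'})$ satisfies \eqref{eq:kernel}, which gives (b). For (c), multiply $\kk^\eps$ by a smooth radial cutoff equal to one on a ball containing $\overline\Omega-\overline\Omega$. This does not change $S^\eps$, and a fixed multiple of the product satisfies \eqref{eq:kernel}.

Put $K(\omega,\omega')=\langle\kk*\ell_{\omega'},J_\omega\rangle$, and let $\bar g$ be the mean of $\bar\sigma$. By \eqref{eq:G} and the free heat kernel bound, $\|\bar g\|_2\le C\log(2M/m)$. Reversal gives $\int K(\omega,\omega')\mu(\dd\omega)=0$. Hence
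\[
\langle\kk*\bar\sigma,J\rangle=\mathcal I_2(K)+\sum_\omega\big(K(\omega,\omega)+\langle\kk*\bar g,J_\omega\rangle\big),
\]
where $\mathcal I_2(K)$ is the compensated sum over pairs $\omega\ne\omega'$. The last summand is odd under reversal, so it has mean zero. The second moment is therefore at most
\begin{equation}\label{eq:three}
2\iint K^2\,\dd\mu\,\dd\mu+2\int\langle\kk*\bar g,J_\omega\rangle^2\dd\mu+2\int K(\omega,\omega)^2\dd\mu .
\end{equation}

By \eqref{eq:Ito}, the second moment of $\int e^{ip\cdot\omega_t}\dd\omega_t$ is at most $CL$. For a bridge it is also at most $CL^2|p|^2$, and hence at most $CL^{5/4}|p|^{1/2}$. Extend the $x$-integral in \eqref{eq:dom} to $\R^2$ and use Plancherel's theorem. For divergence-free $A$ this gives
\begin{equation}\label{eq:current}
\int\langle A,J_\omega\rangle^2\dd\mu\le C\|A\|_{H^{1/4}}^2\int(L^{-3/4}+L)e^{-ML}\dd_\tau L\le CM^{-1/4}\|A\|_{H^{1/4}}^2 .
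\end{equation}
Since $\|\kk*\bar g\|_{H^{1/4}}\le C(\|\bar g\|_1+\|\bar g\|_2)$, this bounds the second term of \eqref{eq:three}.

Under either law in \eqref{eq:dom}, a direct Gaussian computation bounds the second moment of $\hat\ell_\omega(p)$ by $C\min(L^2,L|p|^{-2})$. Thus $\int|\hat\ell_\omega(p)|^2\dd\mu\le C\langle p\rangle^{-3/2}$ and
\[
\int\|\kk*\ell_{\omega}\|_{H^{1/4}}^2\,\dd\mu\le C\int|p|^{-3/2}\langle p\rangle^{-1}\dd p<\infty .
\]
With \eqref{eq:current}, this bounds the first term.

For the third term, split the time integral in $\ell_\omega$ into past and future. Then $K(\omega,\omega)$ is the forward integral of $Y_t=\int_0^t\kk(\omega_t-\omega_{t'})\dd t'$ plus a similar backward integral. For a Brownian motion $B$, Kac's moment formula gives $\|\int_0^L|B_t|^{-5/4}\dd t\|_{L^4}\le CL^{3/8}$, and hence $\|Y_t\|_{L^4}\le CL^{3/8}$. The same holds for the bridge. Indeed, its increments are invariant under cyclic time shifts, and each half of it has density at most $2$ with respect to Brownian motion. By \eqref{eq:Ito} and \eqref{eq:dom}, the third term is at most $C\int(L^{-2}+1)L^{7/4}e^{-ML}\dd_\tau L\le CM^{-3/4}$.

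\medskip
\noindent\emph{Part \textup{(a)}.}
Let $\eps=\eps_T$. Define $S'$ like $S_R$, with $\kk^\eps$ replacing both $\kk_R$ and $\kk_0$ in \eqref{eq:H} and \eqref{eq:scaling}. We first compare $S_R$ with $S'$. Their difference is the phase of the vector potentials
\[
\A_j'=\beta\tau\sum_{l\ne j}(\kk_R-\kk^\eps)(x_j-x_l)-\beta c_\tau\big((\kk_0-\kk^\eps)*\one_\Omega\big)(x_j).
\]
Let $H'=\bigoplus_N\sum_j((\p_j+\A_j')^2+m)$ and $O=\sum_k\tau^k(k!)^{-2}a^*(\varphi)^ka(\varphi)^k$. Summing \eqref{eq:Ginibre} over $k$ gives
\[
\E_\tau e^{i(S_R-S')}=\frac{\Tr[Oe^{-\tau H'}]}{\Tr[Oe^{-\tau\dd\Gamma(h)}]}.
\]
The operator $O$ is nonnegative, and it has an orthonormal basis of real eigenfunctions $\Psi$ in common with $\dd\Gamma(h)$. For real $\Psi$ the cross terms in $\langle\Psi,H'\Psi\rangle$ vanish. Jensen's inequality thus gives
\[
\langle\Psi,e^{-\tau H'}\Psi\rangle\ge\langle\Psi,e^{-\tau\dd\Gamma(h)}\Psi\rangle\Big(1-\tau\Big\langle\Psi,\sum_j|\A_j'|^2\Psi\Big\rangle\Big).
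\]
The law of $X(0)$ is the position distribution in the state proportional to $Oe^{-\tau\dd\Gamma(h)}$. We also have $\|\kk_R-\kk^\eps\|_2^2\le C(|\log R|+\log T)$, $\|\kk_R-\kk^\eps\|_1\le C\max(R,\eps)$ and $\|\kk_0-\kk^\eps\|_1\le C\eps$. Using the correlation bounds of Lemma~\ref{lem:Gauss}, we obtain
\begin{align*}
\tfrac12\E_\tau|e^{iS_R}-e^{iS'}|^2&\le\tau\,\E_\tau\sum_j|\A_j'(X(0))|^2\\
&\le C\tau\log^2T\,(|\log R|+\log T)+C\max(R,\eps)^2\log^3T\longrightarrow0 .
\end{align*}

Next we prove \eqref{eq:static}. Its left side involves $r(t,p)=\sum_\omega r_\omega(t,p)$, where
\[
r_\omega(t,p)=\tau\sum_{0\le n<L/\tau}e^{-ip\cdot\omega_{t+n\tau}}-\int_0^Le^{-ip\cdot\omega_{t'}}\dd t',\qquad 0\le t\le\tau .
\]
Summation by parts writes $r_\omega$ as the integral of a deterministic function, bounded by $\tau$, against $\dd(e^{-ip\cdot\omega})$. There is no boundary term, because $L$ is a multiple of $\tau$. It\^o's formula and \eqref{eq:Ito} give
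\begin{equation}\label{eq:r}
\|r_\omega(t,p)\|_{L^2}\le C\tau\big(|p|\sqrt L+|p|^2L\big).
\end{equation}
By the semigroup property, $\int r_\omega\,\dd\mu_\tau^{\rm loop}=0$. The open paths have bounded total mass. So the Poisson variance formula and \eqref{eq:dom} give \eqref{eq:static}.

Finally, extend $\sigma(t)$ and $r$ periodically in $t$. Since $\kk^\eps(0)=0$,
\[
S'-S^\eps=\beta\sum_\omega\int_0^L\big(\kk^\eps*(\sigma(t)-\bar\sigma)\big)(\omega_t)\circ\dd\omega_t .
\]
Expand $\kk^\eps$ in plane waves. Each of them is divergence-free, and $\int|\hat\kk^\eps(p)|\langle p\rangle^2\dd p\le C\eps^{-3}$. We are led to the integrals $\int e^{ip\cdot\omega_t}r_{\omega'}(t,p)\,\dd\omega_t$.

By the Mecke formula, the sum of $r_{\omega'}$ over $\omega'\ne\omega$ may be replaced by a copy of $r$ independent of $\omega$. By \eqref{eq:Ito} and \eqref{eq:static}, its contribution has $L^1$ norm at most $C\sqrt L\,\tau\langle p\rangle^2\log T$.

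For $\omega'=\omega$, split $r_\omega(t,p)$ into the parts coming from times before and after $t$. The term at time $t$ itself drops out after integration in $p$. The two parts give a forward and a backward integral. Each integrand obeys \eqref{eq:r} up to a boundary term $C\tau$, so the contribution has $L^1$ norm at most $C\sqrt L\,\tau\langle p\rangle^2(1+L)$.

Since $\int\sqrt L(1+L)\,\dd\mu_\tau\le C\tau^{-1/2}$, we conclude that $\E_\tau|S'-S^\eps|\le C\tau^{1/2}\eps^{-3}\log T\to0$.\qed

\subsection{Quartic estimates: proof of Lemma \ref{lem:quartic}}
In this subsection $G$ and $g$ stand for $G_\tau$ and $g_\tau$. The variable $\cU-\cU_\eps$ is the mean of two time averages, over $[0,s]$ and over $[s,\tau]$. They have the same law by reversal. We therefore only consider the first, which has the form
\[
\Xi=f_0+\sum_jf_1(\omega_j)+\sum_{j\ne l}f_2(\omega_j,\omega_l),\qquad f_2(\omega,\omega')=2\tau\int_0^s(\chi_b-v_\eps)(\omega_t-\omega_t')\,\dd t .
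\]
Here $f_0$ is a constant. We have $|f_1|\le C\tau\log T$, because $G,|g|\le c_\tau$ and $\tau v_\eps(0)\le C$.

\medskip
\noindent\emph{Reduction to a Gaussian polynomial.}
Expand $\Xi^q$, sort the terms according to which particle labels coincide, and apply \eqref{eq:factorial}. Call two of the $q$ factors connected if they share a label. The integral against $\varpi_v^{\otimes r}$ factorises over connected components, so
\begin{equation}\label{eq:clusters}
\E_\tau\Xi^q=\mathbf E\sum_{\pi}\prod_{B\in\pi}\Xi_{|B|}(v).
\end{equation}
The sum runs over partitions of $\{1,\dots,q\}$. The term $\Xi_n$ is the sum of the connected diagrams with $n$ factors. In particular $\Xi_1(v)=f_0+\int f_1\,\dd\varpi_v+\iint f_2\,\dd\varpi_v^{\otimes2}$.

For $n\ge2$ there are at most $(Cn^2)^n$ such diagrams. Consider one with $r\le2n$ particles, and let $V=\chi_b+v_\eps$. For arbitrary fixed paths $\omega^1,\dots,\omega^j$, time ordering and the Markov property give
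\[
\int W(\dd\omega)\prod_{i=1}^j\int_0^sV(\omega_t-\omega^i_t)\,\dd t\le j!\,s\|V\|_1\Big(\int_0^s\|e^{t\Delta}V\|_\infty\dd t\Big)^{j-1}\le j!\,\tau(C\log^2T)^{j-1}.
\]
Here the first factor $s\|V\|_1$ comes from the integral over the starting point. We also used $\|e^{t\Delta}V\|_\infty\le C\min(b^{-2},t^{-1})$.

Order the particles so that each one, except the first, is joined to an earlier one by a factor $f_2$. Integrate them out in reverse order. Each integration but the last gains a factor $\tau$, and the last costs at most $|\Omega|$. Each of the $n$ factors carries a $\tau$, and each particle carries $\tau^{-1}\|v\|_\infty^2$. The total power of $\tau$ is $(r-1)+n-r=n-1\ge n/2$. Hence
\[
|\Xi_n(v)|\le\big(Cn^3\tau^{1/2}\log^2T\,(1+\|v\|_\infty)^4\big)^n,\qquad n\ge2 .
\]
There are at most $q^q$ partitions in \eqref{eq:clusters}. With Lemma~\ref{lem:Gauss} we get
\[
\|\Xi\|_{L^q}\le q\|\Xi_1(v)\|_{L^q}+Cq^6\tau^{1/2}\log^6T .
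\]
The shift $a_\tau\varphi$ is bounded, and it acts on a single mode whose variance is bounded below. So the law of $v$ has a density with respect to that of $u_\tau$ that is bounded in $L^2$. Since $\Xi_1$ is a polynomial of degree four, Gaussian hypercontractivity \cite{SimP} gives $\|\Xi_1(v)\|_{L^q}\le Cq^2\|\Xi_1(u_\tau)\|_{L^2}$. It remains to prove that $\|\Xi_1(u_\tau)\|_{L^2}\le C\eps^\theta$.

\medskip
\noindent\emph{The Gaussian estimate.}
For $t\in[0,s]$ let $u_1=e^{-th}u_\tau$, $u_2=e^{-(s-t)h}u_\tau$ and $\rho=u_1\overline{u_2}$. Then $\mathbf E[u_1(x)\overline{u_2(y)}]=G(x,y)$, and $\Xi_1(u_\tau)$ is the average over $t$ of
\[
\iint\chi_b(x-y)\rho(x)\rho(y)-4c_\tau\int\rho+2c_\tau^2|\Omega|-U_{\eps,\tau}(\rho-c_\tau\one_\Omega)-\tau v_\eps(0)\int\rho .
\]
The polynomial $U_{\eps,\tau}$ is extended to complex arguments without conjugation. The last term has $L^2$ norm at most $C\tau\eps^{-2}\log T$. Replacing the first term by $\int\rho^2$ costs at most $b\|\rho\|_2\|\nabla\rho\|_2$, whose $L^2$ norm is at most $bT^C$. Both errors are $O(\eps)$.

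Write $\tilde\rho=\wick{\rho}=\rho-c_\tau\one_\Omega-g$. Wick's theorem gives
\begin{align*}
\int_\Omega(\rho^2-4c_\tau\rho+2c_\tau^2)&=\int\wick{\rho^2}+4\int g\tilde\rho+2\int g^2,\\
U_{\eps,\tau}(\rho-c_\tau\one_\Omega)&=\iint v_\eps(x-y)\,\wick{\rho(x)\rho(y)}+4\int g\,(\zeta_\eps*\tilde\rho)+2\int g^2\\
&\quad+2\iiint\zeta_\eps(z-x)\zeta_\eps(z-y)G(x,y)\Big(\wick{u_1(x)\overline{u_2(y)}}-(\zeta_\eps*\tilde\rho)(z)\Big).
\end{align*}
The difference is a sum of three averages of expressions of the form
\begin{equation}\label{eq:shift}
\int\phi(z)\Big(\wick{\prod_iu^\#_i(z+y_i)}-\wick{\prod_iu^\#_i(z+y_i')}\Big)\dd z,\qquad|y_i|,|y_i'|\le2\eps .
\end{equation}
Each product has at most four factors, and each $u_i^\#$ is $u_1$ or $\overline{u_2}$. The weight $\phi$ is $\one_\Omega$, or $g$, or $G(\cdot+y_1,\cdot+y_2)$. By \eqref{eq:G}, the average of $\|\phi\|_2$ is at most $C|\log\eps|$.

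All covariances of $u_1$ and $u_2$ have the form $\mathcal C=\tau\sum_{n\ge0}e^{-(n\tau+t_0)h}$ with $t_0\in[\tau/2,3\tau/2]$. Their kernels obey the first bound in \eqref{eq:G}, so they are bounded in $L^{16}$. Also $\mathcal C\le h^{-1}$, so $h^{1/4}\mathcal C$ is bounded in Hilbert--Schmidt norm. Translating a variable by $y$ therefore changes the kernel by at most $C|y|^{1/2}$ in $L^2(\R^4)$, and by interpolation by at most $C|y|^{1/14}$ in $L^8(\R^4)$.

By Wick's theorem, the second moment of \eqref{eq:shift} equals $\iint\phi(z)\phi(z')\mathcal D(z,z')$. Here $\mathcal D$ is a finite sum of differences of products of at most four such kernels, and the two products in each difference differ only by translations of size $O(\eps)$. H\"older's inequality gives $\|\mathcal D\|_2\le C\eps^{1/14}$. So \eqref{eq:shift} has $L^2$ norm at most $C\|\phi\|_2\eps^{1/28}$. The lemma follows with $\theta=1/30$.\qed

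\subsection{Comparison estimate: proof of Lemma \ref{lem:compare}}
We may assume $N\ge2$ and $\alpha\le1/8$. Let $\bar\partial=(\partial_1+i\partial_2)/2$, where $\partial_1,\partial_2$ are the two planar derivatives. For $R\in\{0,b\}$, let $Q_j^R$ be the first component of $\p_j+\A_j^R$ plus $i$ times the second. Away from the diagonals, $(Q_j^R)^*Q_j^R=(\p_j+\A_j^R)^2+\operatorname{curl}_j\A_j^R$. Hence the quadratic forms of $H_N^0$ and $\tilde H_N$ are
\[
\mathfrak q_R(\Psi,\Psi)=\sum_j\|Q_j^R\Psi\|^2+2\pi\beta c_\tau N\|\Psi\|^2,\qquad R=0\text{ and }R=b\text{ respectively}.
\]
Define
\[
F=\prod_{j<l}e^{\alpha(w_0-w_b)(x_j-x_l)},\qquad Y=\bar\partial(w_0-w_b).
\]
Then $0\le F\le1$, and $F=1$ unless two particles are closer than $b$. The function $Y$ is odd, and $|Y(z)|\le|z|^{-1}\one_{|z|<b}$. If $z=x_1-x_2$ satisfies $|z|<b$, then $F\le C(|z|/b)^\alpha$. A direct computation gives
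\begin{equation}\label{eq:intertwine}
Q_j^0(F\Psi)=FQ_j^b\Psi,\qquad Q_j^b(F\Psi)=FQ_j^0\Psi-4i\alpha F\sum_{l\ne j}Y(x_j-x_l)\Psi .
\end{equation}
Fix normalised symmetric $f_0$ and $f_b$, and set $\Psi_0=(1+H_N^0)^{-1}f_0$ and $\Psi_b=(1+\tilde H_N)^{-1}f_b$.

\medskip
\noindent\emph{A density bound.}
Use the coordinates $z$, $(x_1+x_2)/2$, $x_3,\dots,x_N$, and let $y$ be any of them other than $z$. Suppose that all $y$-sections of a set $\cB\subset\Omega^N$ have area at most $a$. Then
\begin{equation}\label{eq:density}
\int_\cB|\phi(z)|^2|\Psi_R|^2\le Ca^{1/2}\|\phi\|_{L^2(\R^2)}^2,\qquad R\in\{0,b\}.
\end{equation}
Indeed, the diamagnetic inequality gives $|\Psi_R|\le\Theta:=(1-\Delta)^{-1}|f_R|$ on $\R^{2N}$, and $\|(1-\Delta_z)^{3/4}(1-\Delta_y)^{1/4}\Theta\|\le C$. Now use the embeddings $H^{3/2}(\R^2)\subset L^\infty$ in $z$ and $H^{1/2}(\R^2)\subset L^4$ in $y$, and the Cauchy--Schwarz inequality in $y$.

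Since $\alpha^2\int_{|z|<b}(|z|/b)^{2\alpha}|z|^{-2}\dd z=\pi\alpha$, it follows that
\begin{equation}\label{eq:apriori}
\|\alpha FY(z)\Psi_0\|\le C,\qquad\|\one_{|z|<b}\Psi_R\|\le Cb,\qquad\|(1-F)\Psi_R\|\le CNb .
\end{equation}

\medskip
\noindent\emph{The resolvent identity.}
We first check the form domains. If $\Psi\in C_c^\infty(\Omega^N)$ is symmetric, then $F\Psi$ lies in the domain of $\mathfrak q_0$. Indeed, $|\nabla F|+|\A_j^0|F$ is square integrable, and the squared gradient of a cutoff at distance $r$ from the diagonals contributes $O(r^{2\alpha})$ as $r\to0$. By \eqref{eq:intertwine} and density, $F\Psi_b$ lies in the domain of $\mathfrak q_0$.

Conversely, \eqref{eq:density} shows that $(|\nabla F|+|\A_j^0|F)\Psi_0\in L^2$. So $F\Psi_0$ is in $H^1$ off the diagonals, which are removable because they have codimension two. Since $|F\Psi_0|\le|\Psi_0|\in H_0^1(\Omega^N)$, we get $F\Psi_0\in H_0^1(\Omega^N)$, the domain of $\mathfrak q_b$.

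By \eqref{eq:intertwine} and the oddness of $Y$,
\begin{align*}
\langle f_0,F\Psi_b\rangle-\langle F\Psi_0,f_b\rangle&=\mathfrak q_0(\Psi_0,F\Psi_b)-\mathfrak q_b(F\Psi_0,\Psi_b)\\
&=\sum_{j<l}\big\langle4i\alpha FY(x_j-x_l)\Psi_0,(Q_j^b-Q_l^b)\Psi_b\big\rangle .
\end{align*}
By \eqref{eq:apriori}, the factors $F$ on the far left can be removed at a cost $CNb$. By symmetry, the lemma will follow from
\begin{equation}\label{eq:pair}
\big|\big\langle\alpha FY(z)\Psi_0,(Q_1^b-Q_2^b)\Psi_b\big\rangle\big|\le T^Cb^c .
\end{equation}

\medskip
\noindent\emph{Proof of \eqref{eq:pair}.}
Let $b<d<1$. Let $\cB$ be the set where some pair other than $(1,2)$ is at distance less than $2d$, or where $x_1$ or $x_2$ is within $2d$ of $\partial\Omega$. It is a union of at most $CN^2$ sets to which \eqref{eq:density} applies with $a=Cd$. Also $\|Q_j^b\Psi_b\|\le C$. So the contribution of $\cB$ to \eqref{eq:pair} is at most $CNd^{1/4}$.

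To treat the complement, choose a smooth cutoff $0\le\vartheta\le1$, symmetric in $x_1$ and $x_2$, that equals one outside $\cB$. We require that, on its support, all pairs other than $(1,2)$ are at distance at least $d$, and that $x_1,x_2$ are at distance at least $d$ from $\partial\Omega$. A product of one-pair and one-particle cutoffs does this, with $|\nabla\vartheta|+|\Delta\vartheta|\le(T/d)^C$.

On $L^2(\R^4\times\Omega^{N-2})$, let $H'$ be the operator in which only the pair $(1,2)$ interacts, through $\pm\alpha\kk_b(z)$ and $4\pi\alpha\chi_b(z)$. Then
\[
H'=2Q^*Q+H'',\qquad Q=-2ie^{\alpha w_b(z)}\bar\partial_ze^{-\alpha w_b(z)},
\]
where $H''\ge0$ acts on the other variables. On the support of $\vartheta$ the remaining scalar potentials vanish. The remaining vector potentials are divergence-free and bounded by $(T/d)^C$ there. We have $\|\tilde H_N\Psi_b\|\le1$ and $\|(\p_j+\A_j^b)\Psi_b\|\le1$, so the product rule gives $\|H'\vartheta\Psi_b\|\le(T/d)^C$. Since $Q^*Q$ and $H''$ commute and are nonnegative,
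\[
\|Q^*Q\,\vartheta\Psi_b\|\le(T/d)^C .
\]

Bosonic symmetry makes $\Phi=Q\vartheta\Psi_b$ odd in $z$, so it contains only odd angular momenta $n$. For these, $|n+\alpha|z|w_b'(|z|)|\ge1-\alpha$. Moreover $\Delta w_b\le2|z|^{-2}$. As in the magnetic Hardy inequality of \cite{LW}, we obtain
\[
\|Q^*\Phi\|^2=\int|(\p_z+\alpha\kk_b)\Phi|^2-\alpha\Delta w_b|\Phi|^2\ge\big((1-\alpha)^2-2\alpha\big)\int\frac{|\Phi|^2}{|z|^2}\ge\frac12\int\frac{|\Phi|^2}{|z|^2}.
\]
Hence $\|\one_{|z|<b}\Phi\|\le b(T/d)^C$. Outside $\cB$ we have $|(Q_1^b-Q_2^b)\Psi_b|\le2|\Phi|+(T/d)^C|\Psi_b|$. By \eqref{eq:apriori}, the complement of $\cB$ contributes at most $b(T/d)^C$ to \eqref{eq:pair}. Taking $d$ to be a sufficiently small power of $b$ completes the proof.\qed

\subsection{Large particle numbers: proof of Lemma \ref{lem:large}}
We use the Lieb--Thirring inequality of Lundholm and Seiringer \cite[Theorem 2.2]{LS}. It states that, for $0\le\alpha\le1$ and without external field, the kinetic energy of a normalised state $\Psi$ of ideal anyons is at least $c\alpha\int\varrho_\Psi^2$. Here $\varrho_\Psi$ is the one-body density, of integral $N$, and $c>0$ is universal.

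Since $|\A_{\rm ext}|\le C\log T$, this gives $H_N^0\ge c\alpha N^2-CN\log^2T$. We apply this bound to one half of $H_N^0$ and use \eqref{eq:trace} for the other half:
\[
\Tr_Ne^{-\tau\HH}\le\exp\big(-c\tau^2N^2+C\tau N\log^2T+CT\big).
\]
For $N>T^2$ the first term dominates. As $\Zf\ge1$, the first sum in the lemma is $o(\Zf)$.

For the second sum we can afford to spend only a small fraction $s'=\tau\log^3T$ of the kinetic energy. Let $\mathcal V=2\pi\alpha\sum_{j\ne l}\chi_b(x_j-x_l)$. We claim that
\begin{equation}\label{eq:exclusion}
-s'\sum_j\Delta_j+\mathcal V\ge c\alpha N^2,\qquad T\le N\le T^2 .
\end{equation}
This is a local exclusion argument, in the style of \cite{LPS}. Cover $\Omega$ by at most $N/2$ disjoint squares of side $l=CN^{-1/2}$, and impose Neumann conditions. In each square, keep only the interactions within a maximal family of disjoint pairs. There are at least $N/4$ such pairs in total.

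Rescale a square to unit size. Write a two-particle function as $\phi=\phi_0+\phi^\perp$, where $\phi_0$ is its mean. H\"older's inequality, the Sobolev inequality $\|\cdot\|_{2q}^2\le Cq\|\cdot\|_{H^1}^2$ in one planar variable with $q=\log(l/b)$, and Poincar\'e's inequality give
\[
\iint\chi_{b/l}(x-y)|\phi|^2\ge c|\phi_0|^2-\iint\chi_{b/l}(x-y)|\phi^\perp|^2\ge c|\phi_0|^2-C\log^2T\,\|\nabla\phi\|^2 .
\]
Since $s'\gg\alpha\log^2T$, each pair has energy at least $c\alpha l^{-2}$. This proves \eqref{eq:exclusion}.

The Feynman--Kac--It\^o formula allows us to drop the vector potentials in an upper bound on the trace. With \eqref{eq:exclusion} and the min-max principle,
\[
\Tr_Ne^{-\tau\tilde\HH}\le\exp\big(-c\tau^2N^2+C\tau N\log T\big)\Tr_Ne^{-\tau(1-s')\dd\Gamma(h)} .
\]
For $N>T^{1+\delta}$ the prefactor is at most $e^{-cT^{2\delta}}$. Differentiating the logarithm of the free partition function in $\tau$ gives $\Tr e^{-\tau(1-s')\dd\Gamma(h)}\le e^{Cs'T}\Zf=e^{C\log^3T}\Zf$. The second sum is therefore $o(\Zf)$ as well.\qed

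\end{document}
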